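\documentclass[reqno]{amsart}
\usepackage{amssymb,enumitem}
\usepackage[textwidth=15.5cm,hcentering,top=1in,bottom=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\p}{\partial}
\newcommand{\ep}{\varepsilon}
\newcommand{\hv}{\hat v}
\newcommand{\hw}{\mathfrak h}
\newcommand{\en}{\mathsf e}
\newcommand{\T}{\mathsf T}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\VP}{\mathrm{VP}}
\newcommand{\ini}{\mathrm{in}}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\nm}[1]{\|#1\|}

\title[Nonlinear Landau damping for Vlasov--Maxwell]{Nonlinear Landau damping and the uniform-in-time electrostatic limit of the relativistic Vlasov--Maxwell system: thermal equilibria in high dimensions}
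\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The relativistic Vlasov--Maxwell system is studied on $\R^d$, $d\geq13$, near a homogeneous thermal equilibrium such as the Maxwell--J\"uttner distribution. Every perturbation that is small in suitable Sobolev norms generates a global solution whose electromagnetic field decays and whose particle distribution scatters. No symmetry, analyticity or neutrality is assumed. The estimates are uniform in the speed of light $c\in[1,\infty]$, so they include the unscreened Vlasov--Poisson system near the Maxwellian. As $c\to\infty$, the nonlinear solutions converge to their Vlasov--Poisson counterparts uniformly in time and at an algebraic rate, together with their scattering states. The main tool is a dispersive estimate for the whole linearised flow that needs no velocity regularity and does not locate the roots of the dispersion relations. The three-dimensional problem is not resolved.
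\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
\subsection{The relativistic system and its electrostatic limit}
A collisionless plasma that is slightly disturbed from a homogeneous equilibrium is expected to relax: its field should decay, and its particles should end up moving freely. For the Vlasov--Maxwell system on the whole space, this form of Landau damping has been established after linearisation~\cite{HKNR25,Smith}. The linear theory also shows what the nonlinear problem has to overcome. Light waves are not damped at all. Langmuir waves become resonant with the particles at a threshold wave number, near which their damping is arbitrarily weak. The magnetic field contains a mode that relaxes only at a rate proportional to $|k|^3$.

This paper proves nonlinear Landau damping in the presence of all three effects when the space dimension is large. In the same setting it answers the nonlinear, relativistic form of the question studied by Smith~\cite{Smith}, namely whether Vlasov--Poisson approximates the dynamics for all times at once as $c\to\infty$.

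Let $\ep=1/c\in[0,1]$. The Lorentz factor, kinetic energy and velocity of a particle with momentum $v\in\R^d$ are
\[
\gamma=(1+\ep^2|v|^2)^{1/2},\qquad \en=\frac{|v|^2}{1+\gamma},\qquad \hv=\nabla_v\en=\frac v\gamma .
\]
The magnetic field is an antisymmetric matrix $B$, and the Lorentz force is $\mathcal F=E+\ep B\hv$. For $c<\infty$ the system reads
\begin{equation}\label{VM}
\begin{cases}
\p_tf+\hv\cdot\nabla_xf+\mathcal F\cdot\nabla_vf=0,\\
\p_tB+c\,\nabla_x\wedge E=0,\qquad \nabla_x\cdot E=\int f\,dv-n_0,\\
-\p_tE+c\,\nabla_x\cdot B=\int\hv f\,dv,\qquad \nabla_x\wedge B=0.
\end{cases}
\end{equation}
Here $\nabla_x\wedge$ is the exterior derivative, so that $(\nabla_x\wedge E)_{ij}=\p_iE_j-\p_jE_i$, and $(\nabla_x\cdot B)_i=\sum_j\p_jB_{ij}$. Set $\QQ=\nabla_x\Delta_x^{-1}\nabla_x\cdot$ and $\PP=I-\QQ$. For $c=\infty$, \eqref{VM} is understood as the Vlasov--Poisson system: $\hv=v$, $B=0$ and $E=\nabla_x\Delta_x^{-1}(\int f\,dv-n_0)$.

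The equilibria considered are $\mu=\varphi(\en)$, with $n_0=\int\mu\,dv$, where $\varphi(\tau)=\int_\tau^\infty e^{-\Theta}$ and $\Theta\in C^\infty([0,\infty))$ satisfies, for some $a_0>0$,
\begin{equation}\label{hyp}
\Theta(\tau)\geq4a_0\tau-C,\qquad |\Theta^{(j)}(\tau)|\leq C_j\jb{\tau}^{1-j}\quad(j\geq1).
\end{equation}
This covers the Maxwell--J\"uttner and Fermi--Dirac distributions at every positive temperature. At $c=\infty$ the former is the Maxwellian. Set
\[
m=e^{-\Theta(\en)/2},\qquad \ell=\nabla_v\log m,\qquad\text{so that}\qquad\nabla_v\mu=-m^2\hv .
\]
Since $\en\geq\jb v-1$ and $|\hv|^2\leq2\en$, the following hold uniformly in $c$ for $|\beta|\geq1$:
\begin{equation}\label{coeff}
m\lesssim e^{-2a_0\jb v},\qquad \ep|\hv|\leq1,\qquad|\ell|\lesssim\jb v,\qquad |\p_v^\beta\hv|+|\p_v^\beta\ell|\lesssim_\beta1 .
\end{equation}

Write $f=\mu+mh$, $\rho[h]=\int mh\,dv$ and $j[h]=\int m\hv h\,dv$. The magnetic force annihilates radial functions, so $w=(E,B,h)$ solves
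\begin{equation}\label{pert}
\begin{cases}
\p_th+\hv\cdot\nabla_xh=m\hv\cdot E+n,\qquad n:=-\mathcal F\cdot\nabla_vh-(\ell\cdot E)h,\\
\p_tE=c\,\nabla_x\cdot B-j[h],\qquad\p_tB=-c\,\nabla_x\wedge E .
\end{cases}
\end{equation}
When $c=\infty$, the second line is replaced by $\p_tE=-\QQ j[h]$. A triple $w$ is called \emph{admissible} if $\nabla_x\cdot E=\rho[h]$ and $\nabla_x\wedge B=0$, with in addition $B=0$ and $E=\QQ E$ when $c=\infty$. Since $\nabla_v\cdot\mathcal F=0$, one has $\rho[n]=0$, and admissibility is propagated. The linearised flow, obtained by deleting $n$, is denoted $U(t)$.

\subsection{Main results}
Let $\mathbb V$ be the Hilbert space of triples $(E,B,h)$, with $E$ a vector, $B$ an antisymmetric matrix and $h\in L^2_v$. Its squared norm is $|E|^2+\frac12\sum B_{ij}^2+\nm{h}_{L^2_v}^2$. Unless variables are displayed, $L^p$, $W^{s,p}$ and $H^s$ refer to $x$ alone, for functions with values in $\mathbb V$ or one of its factors. Thus $\nm{h}_{L^4}=\nm{h}_{L^4_xL^2_v}$. Write $F=(E,B)$, and let $h^\sharp(t,x,v)=h(t,x+t\hv,v)$ be the profile along free transport. Define
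\[
\mathcal D_N(w)=\nm{w}_{W^{N,4/3}}+\nm{F}_{H^N}+\nm{e^{a_0\jb v}h}_{H^N_{x,v}},\qquad \alpha_*=\frac d6-\frac2d .
\]
The inequality $\alpha_*>2$ holds exactly when $d\geq13$.

\begin{theorem}[Nonlinear damping, scattering and the electrostatic limit]\label{main}
Fix $d\geq13$, $\alpha\in(2,\alpha_*)$, an integer $s\geq0$ and $\Theta$ satisfying~\eqref{hyp}. There exist an integer $N$ and $\mathcal D_*>0$ with the following properties, in which no constant depends on $c$.

Let $c\in[1,\infty]$, and let $w_\ini$ be admissible with $\mathcal D:=\mathcal D_N(w_\ini)\leq\mathcal D_*$. Then~\eqref{pert} has a unique global solution $w$ with initial value $w_\ini$ and locally bounded energy~\eqref{energy}. For all $t\geq0$ the following hold.
\begin{enumerate}[label=(\roman*)]
\item\label{i} $\nm{w(t)}_{H^N}\lesssim\mathcal D$, and
\[
\nm{w(t)}_{W^{s,4}}+\nm{w(t)}_{W^{s,\infty}}\lesssim\mathcal D\jb t^{-\alpha}.
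\]
\item\label{ii} There exists $w_+\in H^s$ such that
\[
\nm{w(t)-U(t)w_+}_{H^s}\lesssim\mathcal D^2\jb t^{2-2\alpha}.
\]
\item\label{iii} There exists $h_\infty\in L^2_vW^{s,\infty}_x$ such that
\[
\nm{h^\sharp(t)-h_\infty}_{L^2_vW^{s,\infty}_x}\lesssim\mathcal D\jb t^{1-\alpha}.
\]
\end{enumerate}

Moreover, let $w$ be such a solution with $c<\infty$, let $w^\VP$ be such a solution with $c=\infty$, and set
\[
\mathcal M=\nm{\QQ E_\ini-E^\VP_\ini}_{L^2}+\nm{e^{a_0\jb v}(h_\ini-h^\VP_\ini)}_{L^2}.
\]
Then
\begin{equation}\label{limit1}
\sup_{t\geq0}\nm{h^\sharp(t)-h^{\VP,\sharp}(t)}_{L^2_vW^{s,\infty}_x}+\nm{h_\infty-h^\VP_\infty}_{L^2_vW^{s,\infty}_x}\lesssim(\mathcal M+c^{-1})^{1-\frac1\alpha},
\end{equation}
and, for all $t\geq0$,
\begin{equation}\label{limit2}
\nm{E(t)-E^\VP(t)}_{W^{s,\infty}}+\nm{B(t)}_{W^{s,\infty}}\lesssim\jb{ct}^{-3}+(\mathcal M+c^{-1})^{1-\frac1\alpha}.
\end{equation}
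\end{theorem}

\begin{remark}[Rates]
Part~\ref{i} gives the decay of the fields and of the charge and current densities. The exponent $1-1/\alpha$ exceeds $1/2$ and can be taken close to $1$ when $d$ is large. The exponent $1$ is the sharp one in the linear problem of~\cite{Smith}. No rate in Theorem~\ref{main} is claimed to be optimal.
\end{remark}

\begin{remark}[Choice of frames]
In~\eqref{limit1}, each solution is followed along its own free transport. As observed in~\cite{Smith}, this is unavoidable, because relativistic and Newtonian free trajectories separate on times of order $c^2$.
\end{remark}

\begin{remark}[Initial data]
For $h_\ini$ small, smooth and compactly supported, $\nabla_x\Delta_x^{-1}\rho[h_\ini]$ lies in $W^{N,4/3}$ by the Hardy--Littlewood--Sobolev inequality. The total charge may therefore be non-zero. Using the same $h_\ini$ for every $c$ gives $\mathcal M\lesssim c^{-2}$. The fields $\PP E_\ini$ and $B_\ini$ do not enter $\mathcal M$ and need not vanish as $c\to\infty$. They produce the initial layer in~\eqref{limit2}.
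\end{remark}

\subsection{Existing results}
\subsubsection*{The Vlasov--Poisson system}
Nonlinear Landau damping was proved on the torus by Mouhot and Villani~\cite{MV}, and on the whole space for screened interactions in~\cite{BMM18,HKNR21s}. Without screening, the linearised field contains Langmuir waves~\cite{BMM22,HKNR21l}. Their passage through the survival threshold is described in~\cite{Ng26,LNX}. Nonlinear damping without screening was proved for the Poisson equilibrium, whose heavy tail damps these waves strongly, in three dimensions~\cite{IPWW,NWZ} and in two~\cite{IN}. Nguyen~\cite{Ng24} treated undamped oscillations in the nonlinear Vlasov--Klein--Gordon system, whose waves are faster than all particles.

\subsubsection*{The Vlasov--Maxwell system}
Without a background, small solutions disperse~\cite{GS,Big}, and global regularity for large three-dimensional data was recently announced~\cite{OAI}. Near homogeneous equilibria, Han-Kwan, Nguyen and Rousset proved stability on long finite intervals on the torus~\cite{HKNR18}. They also proved linear damping on $\R^3$ for analytic radial equilibria at fixed $c$~\cite{HKNR25}, where the $|k|^3$ magnetic mode was identified. That paper and~\cite{Smith} are the closest to the present one. Nonlinear damping for this system is recorded as open in~\cite{Ng24}, and none of these works proves it in any dimension.

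\subsubsection*{The electrostatic limit}
Convergence on finite time intervals is classical~\cite{AU,Deg,Sch}. Hong and Pankavich~\cite{HP} compared relativistic and Newtonian scattering states near vacuum for short-range forces. Smith~\cite{Smith} obtained uniform-in-time convergence with Maxwell coupling, for Newtonian transport linearised about the Poisson equilibrium on $\R^3$.

\subsection{Extensions and limitations}
\subsubsection*{The dimension}
Theorem~\ref{main} falls short of the physical case $d=3$. Phase mixing makes $\nabla_vh$ larger than $h$ by a factor $t$, so the energy estimate below needs the field to decay faster than $t^{-2}$. This rate is propagated in $L^4$, which calls for linear $L^1$--$L^\infty$ decay faster than $t^{-4}$. The magnetic mode decays like $t^{-d/3}$, and hence $d\geq13$. In three dimensions the waves decay only like $t^{-3/2}$, and one would have to analyse their resonances with each other and with the particles.

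\subsubsection*{The equilibrium}
Isotropy decouples the longitudinal and transverse fields at the linear level, and $\varphi'<0$ makes $U(t)$ unitary. Equilibria that are anisotropic, non-monotone or polynomially decaying are not treated.

\subsection{Outline of proof}
\begin{itemize}
\item Section~\ref{s2} expresses the linearised fields through two dispersion functions. The unitary structure used there is the quadratic part of the classical energy--Casimir functional; see~\cite{Gar}.
\item Section~\ref{s3} estimates the field kernels. The resonant region is handled by integrating by parts along a \emph{complex} vector field that annihilates the dispersion function exactly. Undamped, weakly damped and threshold waves are thereby treated together, uniformly in $c$. The argument is in the spirit of commutator proofs of resolvent smoothness~\cite{JMP}; integration in the wave number near the threshold is also used in~\cite{LNX}.
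\item Section~\ref{s4} combines these bounds with unitarity and transport dispersion. The resulting estimate for $U(t)$ needs no velocity derivative of the data, which is what allows it to be applied to $n$.
\item Section~\ref{s5} proves a high-order energy bound. A time-dependent velocity weight, of the kind used in~\cite{DYZ}, absorbs the unbounded coefficient $\ell$.
\item Section~\ref{s6} closes the argument by the $L^{p'}$--$L^p$ method of~\cite{KP,Sha}. For the limit, the transverse impulse is removed by passing to the canonical momentum. This is a nonlinear version of the integration by parts along characteristics in~\cite{Smith}.
\end{itemize}

\section{The linearised flow and its dispersion functions}\label{s2}
At each spatial frequency $k$, the generator of $U(t)$ is skew-adjoint on the complexification of $\mathbb V$. Indeed, it is the sum of multiplication by $-ik\cdot\hv$, the Maxwell matrix and a bounded skew-symmetric coupling. Hence $U(t)$ is a Fourier multiplier with unitary symbol. Write $r=|k|$ and $\theta=k/r$. A tilde denotes the spatial Fourier transform followed by $\int_0^\infty e^{i\omega t}\cdot\,dt$, where $\Im\omega>0$, and $z=\omega/r$.

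\subsection{Response functions}
Let $q$, $q_L=u^2q$ and $q_T$ be the densities of the images of $m^2dv$, $m^2\hv_1^2dv$ and $m^2\hv_2^2dv$ under $v\mapsto u=\hv_1$. They are even, vanish for $|u|\geq c$ and are positive for $0<|u|<c$. Also $q_T(0)>0$.

The map $v\mapsto\hv$ has Jacobian $\gamma^{-d-2}$. Each $\p/\p\hv_i$ is a vector field in $v$ whose coefficients, with their derivatives, are polynomially bounded uniformly in $\ep$. By~\eqref{coeff}, the three densities therefore remain bounded in the Schwartz space for $\ep\in[0,1]$. Their Fourier transforms are pointwise continuous in $\ep$, so the densities are continuous in $\ep$ in the Schwartz topology.

For a Schwartz function $p$, set
\[
C_p(z)=\int_\R\frac{p(u)}{z-u}\,du=-i\int_0^\infty e^{iz\tau}\widehat p(\tau)\,d\tau .
\]
This function is smooth on $\{\Im z\geq0\}$, satisfies $|C_p^{(j)}(z)|\lesssim\jb z^{-1-j}$, and has $\Im C_p=-\pi p$ on the real axis when $p$ is real. For even $p$, the identity $zC_p=\int p+C_{up}$ may be iterated to give
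\begin{equation}\label{expansion}
zC_p(z)=\int p+z^{-2}\int u^2p+O(|z|^{-4}),\qquad|(zC_p)^{(j)}|\lesssim\jb z^{-2-j}\quad(j\geq1),
\end{equation}
and the expansion may be differentiated. For $\bullet\in\{L,T\}$, define $S_\bullet(z)=zC_{q_\bullet}(z)$ and
\[
D_\bullet(\omega,r)=\omega^2-\nu^2r^2-S_\bullet(z),\qquad \nu=0\ \text{ for }L,\qquad\nu=c\ \text{ for }T .
\]
Transverse quantities are considered only for $c<\infty$. With $k_D^2=\int m^2dv$, the same identity gives
\begin{equation}\label{DL}
D_L=z^2\bigl(r^2+k_D^2-zC_q(z)\bigr).
\end{equation}

\subsection{The field kernels}
Consider a linear solution with $h(0)=0$ and $\nabla_x\wedge B=0$, without imposing Gauss's law. By isotropy,
\[
\widetilde h=\frac{i\,m\hv\cdot\widetilde E}{\omega-k\cdot\hv},\qquad \widetilde{j[h]}=\frac i\omega(S_L\QQ+S_T\PP)\widetilde E .
\]
Write $\widehat B=\theta\wedge\mathsf b$, where $\mathsf b=-\widehat B\theta$. Maxwell's equations become $\p_t\widehat E=-icr\mathsf b-\widehat j$ and $\p_t\mathsf b=-icr\PP\widehat E$. Solving them gives
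\[
\QQ\widehat E(t)=\Bigl(g_L+\frac{r^2}{r^2+k_D^2}\Bigr)\QQ\widehat E(0),\qquad
\begin{pmatrix}\PP\widehat E(t)\\ \mathsf b(t)\end{pmatrix}=\begin{pmatrix}g_2&g_1\\ g_1&g_0\end{pmatrix}\begin{pmatrix}\PP\widehat E(0)\\ \mathsf b(0)\end{pmatrix},
\]
where the scalar kernels, functions of $(t,r)$, are determined by
\begin{gather}
\widetilde g_2=\frac{i\omega}{D_T},\qquad\widetilde g_1=\frac{icr}{D_T},\qquad\widetilde g_0=\frac{i(\omega-C_{q_T}(z)/r)}{D_T},\label{gT}\\
\widetilde g_L=\frac{i\omega}{D_L}-\frac i\omega\,\frac{r^2}{r^2+k_D^2}=\frac{i\,r\,C_q(z)}{(r^2+k_D^2)(r^2+k_D^2-zC_q(z))}.\label{gL}
\end{gather}
The static term separated from $g_L$ is Debye screening. Unitarity gives
\begin{equation}\label{trivial}
|g_L|,|g_0|,|g_1|,|g_2|\leq2,\qquad|\omega/D_\bullet|\leq1/\Im\omega .
\end{equation}

\begin{lemma}[Lower bounds]\label{lower}
There exist $\omega_0,\eta_0\in(0,1)$, independent of $c$, such that the following hold for $r>0$ and $\Im\omega\geq0$.
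\begin{enumerate}[label=(\roman*)]
\item\label{lo} If $|\omega|\leq3\omega_0$, then
\[
|D_T|\gtrsim c^2r^2+\min\{1,|z|\},\qquad|r^2+k_D^2-zC_q(z)|\gtrsim\jb z^{-2}.
\]
\item\label{hi} Let $D=D_\bullet$ and $\Delta=|\omega|^2+\nu^2r^2$. If $|\Re\omega|\geq\omega_0$, $\Im\omega\leq\eta_0$ and $|D|\leq\eta_0\Delta$, then
\[
|\omega|^2\sim1+\nu^2r^2,\qquad|r\p_rD|\gtrsim\nu^2r^2+\jb z^{-2}.
\]
\end{enumerate}
\end{lemma}
The proof is given in Appendix~\ref{appA}.

\section{Decay of the field kernels}\label{s3}
\begin{proposition}[Kernel bounds]\label{kernel}
Let $g=g_p$ with $p\in\{0,1,2\}$, or let $g=g_L$ and $p=2$. Let $Y$ be a polynomial and $\eta\in(0,1/10)$. There exists $K_0=K_0(d,\eta)$ such that, uniformly in $c$ and $x$,
\[
\Bigl|\int_{\R^d}e^{ik\cdot x}g(t,r)Y(\theta)\jb r^{-K_0}dk\Bigr|\lesssim\jb t^{-\beta_p},\qquad\beta_p:=(1-2\eta)\frac{d+2p}3 .
\]
\end{proposition}

\begin{proof}
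By~\eqref{trivial}, $t$ may be assumed large. Set $\mathcal J(r,x)=\int_{\mathbb S^{d-1}}e^{irx\cdot\theta}Y(\theta)\,d\theta$. Stationary phase on the sphere and direct differentiation give
\begin{equation}\label{sphere}
|\mathcal J|\lesssim\jb{rx}^{-\frac{d-1}2},\qquad|(r\p_r)^j\mathcal J|\lesssim\jb{rx}^j .
\end{equation}
Decompose the integral dyadically as $\sum_\Lambda\int g\,\psi_\Lambda\mathcal J\,r^{d-1}dr$, where $\psi_\Lambda$ is supported on $r\sim\Lambda$ and includes the factor $\jb r^{-K_0}$. Each term is $O(\Lambda^d\jb\Lambda^{-K_0})$. The scales $\Lambda\leq t^{-4/9}$ thus contribute $O(t^{-4d/9})$, which suffices because $4d/9\geq(d+4)/3$. The scales $\Lambda\geq t^\eta$ are acceptable if $K_0$ is large.

Fix one of the $O(\log t)$ remaining scales and write $\Lambda_-=\min\{1,\Lambda\}$. A quantity is called negligible if it is $O(t^{-M})$ for every $M$.

Invert the Laplace transform on the line $\omega=y+i/t$:
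\[
g(t,r)=\frac e{2\pi}\int_\R e^{-iyt}\,\widetilde g(y+i/t,r)\,dy .
\]
Let $\chi\in C_c^\infty(-2,2)$ equal $1$ on $[-1,1]$. Inserting $\chi(y/\omega_0)$ and its complement splits $g$ as $g^{\rm lo}+g^{\rm hi}$. The first part is the convolution in time of a bounded function with a fixed Schwartz function. Both parts are therefore bounded.

\smallskip\noindent\emph{High temporal frequencies.}
If $\jb{\Lambda x}\geq\Lambda_-^2t^{1-\eta}$, then~\eqref{sphere} bounds the contribution of $g^{\rm hi}$ by
\[
\Lambda^d\jb\Lambda^{-K_0}(\Lambda_-^2t^{1-\eta})^{-\frac{d-1}2}\lesssim t^{-(1-\eta)\frac{d-1}2}.
\]
This suffices because $(d-1)/2\geq(d+4)/3$. Suppose now that $\jb{\Lambda x}\leq\Lambda_-^2t^{1-\eta}$.

Call a function of $(y,r)$ a symbol of size $\mathsf s$ if it and all its derivatives with respect to $y\p_y$ and $r\p_r$ are pointwise $O(\mathsf s)$. On $|y|\geq\omega_0$, \eqref{expansion} shows that $D$ is a symbol of size $\Delta$. The numerators in~\eqref{gT}, and $i\omega$ in~\eqref{gL}, are symbols of size $\Delta^{1/2}$. The cutoff $\zeta=\chi(2|D|^2/(\eta_0\Delta)^2)$ is a symbol of size $1$. Consequently $(1-\zeta)$ times each of these quotients is a symbol of size $|y|^{-1}$, as is the static term in~\eqref{gL}. Repeated integration by parts in $y$ makes their contributions negligible.

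On the support of $\zeta$, Lemma~\ref{lower}\ref{hi} applies. Introduce the complex vector field
\[
X=\p_y-\frac{\p_\omega D}{r\p_rD}\,r\p_r,\qquad\text{which satisfies}\qquad X\Bigl(\frac{e^{-iyt}}D\Bigr)=-it\,\frac{e^{-iyt}}D .
\]
Here $\p_\omega D$ is a symbol of size $|y|$. The denominator $r\p_rD=-2\nu^2r^2+zS_\bullet'(z)$ is a symbol of size $\nu^2r^2+\jb z^{-2}$ and is bounded below by the same quantity. Since $y^2\sim1+\nu^2r^2$, and $\nu=0$ or $\nu\geq1$, this quantity is $\gtrsim\Lambda_-^2y^2$. The coefficient of $r\p_r$ in $X$ is therefore a symbol of size $\Lambda_-^{-2}|y|^{-1}$.

Integrate by parts $M$ times along $X$ in the $(y,r)$ integral. No derivative falls on $1/D$. By~\eqref{sphere}, each step gains a factor
\[
\frac{\jb{\Lambda x}}{t\Lambda_-^2|y|}\leq\frac{t^{-\eta}}{|y|},
\]
while $\Delta^{1/2}/|D|\lesssim t$ by~\eqref{trivial}. The result is $O(t^{1-M\eta})$, so this part is negligible too.

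\smallskip\noindent\emph{Low temporal frequencies.}
Here $|\omega|\leq3\omega_0$. By~\eqref{gL}, \eqref{expansion} and Lemma~\ref{lower}\ref{lo}, $|\p_\omega^j\widetilde g_L|\lesssim\Lambda_-^{-j}$. As $\Lambda_-t\geq t^{5/9}$, integration by parts shows that $g_L^{\rm lo}$ is negligible.

For the transverse kernels, the same references give
\[
|\p_\omega^jD_T|\lesssim(\Lambda_-+|\omega|)^{-j}\quad(j\geq1),\qquad(\Lambda_-+|\omega|)|D_T|\gtrsim\Lambda_-^3+|\omega| .
\]
The $j$-th derivatives of the numerators in~\eqref{gT} are $O((1+cr+r^{-1})(\Lambda_-+|\omega|)^{-j})$. Since $|D_T|\gtrsim c^2r^2$, it follows that
\[
|\p_\omega^j\widetilde g_p|\lesssim\Lambda_-^{-3}(\Lambda_-^3+|\omega|)^{-j}.
\]
Set $\tau=t^{-1+\eta}$. If $\Lambda_-^3\geq\tau$, integration by parts makes $g_p^{\rm lo}$ negligible. Otherwise it makes the part carrying the factor $1-\chi(y/\tau)$ negligible.

There remains the region $|\omega|\lesssim\tau$, $r\lesssim\tau^{1/3}$, in which $|z|\leq1$ because $\Lambda\geq t^{-4/9}$. There $|D_T|\gtrsim c^2r^2+|\omega|/r$, so that
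\[
|\widetilde g_p|\lesssim|\omega|^{-1}(r|\omega|)^{p/2}\lesssim|\omega|^{-1}\tau^{2p/3}.
\]
As $|\omega|\geq1/t$, integration in $y$ and $r$ gives $O(\tau^{(d+2p)/3}\log t)$. Summing over the scales completes the proof.
\end{proof}

\section{Dispersion for the full linearised flow}\label{s4}
Let $\T(t)h=h(x-t\hv,v)$ denote free transport.

\begin{proposition}[Dispersive estimate]\label{dispersive}
There exists $K_1=K_1(d)\geq d$ such that, for all admissible $w=(E,B,h)$, uniformly in $c\in[1,\infty]$ and $t\geq0$,
\[
\nm{U(t)w-(0,0,\T(t)h)}_{L^4}\lesssim\jb t^{-\alpha_*}\nm{w}_{W^{K_1,4/3}} .
\]
\end{proposition}

The proof uses the following variants of the transport estimates in~\cite{CP}.

\begin{lemma}[Free transport]\label{transport}
Let $a(v)$ be $m$ or a component of $m\hv$, and let $\psi=\psi(x)$. For $t>0$,
\begin{gather}
\nm{\T(t)(a\psi)}_{L^\infty}\lesssim\min\{\nm\psi_{L^\infty},t^{-d/2}\nm\psi_{L^2}\},\label{t1}\\
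\Bigl\|\int a\,\T(t)h\,dv\Bigr\|_{L^1}+t^{d/2}\Bigl\|\int a\,\T(t)h\,dv\Bigr\|_{L^2}\lesssim\nm h_{L^1},\label{t2}\\
\nm{\T(t)h}_{L^4}\lesssim t^{-d/4}\nm{\jb v^dh}_{L^2_xL^4_v}.\label{t3}
\end{gather}
\end{lemma}
\begin{proof}
Since $\gamma\leq\jb v$, a change of variables gives, for every $x$,
\[
\nm{\jb v^{-(d+2)/2}\psi(x\pm t\hv)}_{L^2_v}\leq t^{-d/2}\nm\psi_{L^2}.
\]
This yields~\eqref{t1}, and~\eqref{t2} follows by duality. For~\eqref{t3}, pair $\int|\T(t)h|^2dv$ with $\psi\in L^2$, shift $x$, and apply the Cauchy--Schwarz inequality in $v$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{dispersive}]
For an arbitrary triple $w$, set $\phi=(k_D^2-\Delta_x)^{-1}(\nabla_x\cdot E-\rho[h])$ and
\[
w'=(E',B',h')=(E+\nabla_x\phi,\,B,\,h+m\phi).
\]
Then $w'$ satisfies Gauss's law, and $\nm{w'}_{W^{K-2,1}}\lesssim\nm w_{W^{K,1}}$ for every $K\geq2$. Let $\Pi w$ be obtained from $w'$ by projecting $B'$ onto closed forms, or, if $c=\infty$, by replacing $(E',B')$ with $(\QQ E',0)$. Thus $\Pi$ is bounded on $L^2$, takes admissible values and fixes admissible triples. The operator
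\[
\mathcal R(t)w=U(t)\Pi w-(0,0,\T(t)h)
\]
is bounded on $L^2$, uniformly in $t$. It is claimed that, for some large $K=K(d)$,
\begin{equation}\label{L1}
\nm{\mathcal R(t)w}_{L^\infty}\lesssim\jb t^{-2\alpha_*}\nm w_{W^{K,1}} .
\end{equation}
The Riesz--Thorin theorem for Hilbert-valued functions, applied to $\mathcal R(t)(1-\Delta_x)^{-K}$, then proves the proposition with $K_1=2K$.

Normalise $\nm w_{W^{K,1}}=1$, write $U(t)\Pi w=(F(t),h(t))$, and let $\rho_\tau$ and $j_\tau$ be the charge and current of $\T(\tau)h'$. Let $G(t)$ be the multiplier on fields built from $g_L,g_0,g_1,g_2$, without the static term. Its angular factors already contain the projections in $\Pi$.

The triple $(F(t),h(t)-\T(t)h')$ has zero initial particle component and solves the linear system with the external current $j_t$. Duhamel's formula therefore gives
\begin{align}
F(t)&=G(t)F'-\int_0^tG(t-\tau)(j_\tau,0)\,d\tau-\bigl(\nabla_x(k_D^2-\Delta_x)^{-1}\rho_t,0\bigr),\label{Frep}\\
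h(t)-\T(t)h&=\T(t)(m\phi)+\int_0^t\T(t-\tau)\bigl(m\hv\cdot E(\tau)\bigr)\,d\tau .\label{hrep}
\end{align}
The last term of~\eqref{Frep} collects the static contributions. It is obtained from the identity $\QQ E'-\int_0^t\QQ j_\tau\,d\tau=\nabla_x\Delta_x^{-1}\rho_t$, which follows from Gauss's law and the continuity equation. By~\eqref{t2} and Sobolev's embedding, this term is $O(\jb t^{-d/2})$ in $L^\infty$. By~\eqref{t1}, so is $\T(t)(m\phi)$.

Set $\vartheta=1-2/d$. Splitting at $\tau=t/2$ shows that, for $0<\beta\leq d/2$,
\begin{equation}\label{conv}
\int_0^t\min\{\jb{t-\tau}^{-\beta},\jb\tau^{-d/2}\}\,d\tau\lesssim\jb t^{-\vartheta\beta}.
\end{equation}
The integrand of~\eqref{Frep} can be bounded in $L^\infty$ in two ways. Proposition~\ref{kernel} and the $L^1$ bound in~\eqref{t2} give $\jb{t-\tau}^{-\beta_2}$ for its electric part and $\jb{t-\tau}^{-\beta_1}$ for its magnetic part. Sobolev's embedding, \eqref{trivial} and the $L^2$ bound in~\eqref{t2} give $\jb\tau^{-d/2}$ for both. Since $\beta_1\geq\vartheta\beta_2$ and $\beta_0\geq\vartheta\beta_1$, \eqref{conv} yields
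\[
\nm{E(t)}_{L^\infty}\lesssim\jb t^{-\vartheta\beta_2},\qquad\nm{B(t)}_{L^\infty}\lesssim\jb t^{-\vartheta\beta_1}.
\]
Unitarity gives $\nm{E(\tau)}_{L^2}\lesssim1$. By~\eqref{t1} and~\eqref{conv}, the integral in~\eqref{hrep} is therefore $O(\jb t^{-\vartheta^2\beta_2})$ in $L^\infty$. Finally,
\[
\vartheta\,\frac{d+2}3=\frac d3-\frac4{3d},\qquad\vartheta^2\,\frac{d+4}3=\frac d3-\frac4d+\frac{16}{3d^2}.
\]
Both numbers exceed $2\alpha_*$, so~\eqref{L1} holds once $\eta=\eta(d)$ is small.
\end{proof}

\section{Weighted energy estimates}\label{s5}
Fix
\[
\delta=\frac{\alpha_*-\alpha}{d^2},\qquad K=K_1+s+2d,\qquad\kappa(t)=(1+t)^{-1-\delta},\qquad\lambda(t)=\frac{a_0}2\kappa(t).
\]
In particular $d\delta\leq\alpha_*-2$. Set $W=e^{\lambda\jb v}$ and $\hw=Wh$. The first equation of~\eqref{pert} becomes
\begin{equation}\label{weq}
\mathcal L\hw=Wm\hv\cdot E,\qquad\mathcal L:=\p_t+\hv\cdot\nabla_x+\mathcal F\cdot\nabla_v+|\lambda'|\jb v+\ell_t\cdot E,
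\end{equation}
where $\ell_t=\ell-\lambda\nabla_v\jb v$ obeys the same bounds as $\ell$. Define the energy
\begin{equation}\label{energy}
\mathcal E(t)=\nm{(F,\hw)}_{H^N}+\kappa^N\nm{\nabla_v^N\hw}_{L^2}+\kappa\nm{\jb v^N\hw}_{L^2},
\end{equation}
so that $\mathcal E(0)\lesssim\mathcal D$. By Plancherel's theorem and Young's inequality,
\begin{equation}\label{mixed}
\nm{\p_x^a(\kappa\p_v)^\beta\hw}_{L^2}\lesssim\mathcal E\quad(|a|+|\beta|\leq N),\qquad\nm{\jb v\hw}_{H^{N-1}}\lesssim\kappa^{-1}\mathcal E .
\end{equation}
Throughout this section, $w$ is a solution on $[0,t_1]$ satisfying
\begin{equation}\label{boot}
\mathcal E(t)\leq\mathcal B,\qquad\nm{w(t)}_{L^4}\leq\mathcal B(1+t)^{-\alpha_*}.
\end{equation}

\begin{proposition}[Energy bound]\label{en}
If $N$ is large and $\mathcal B$ is small, independently of $c$ and $t_1$, then $\mathcal E(t)\lesssim\mathcal D$ on $[0,t_1]$.
\end{proposition}

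Two lemmas are needed. The first, proved in Appendix~\ref{appB}, fixes $N$. In it and below, $Z$ denotes any operator $\jb v^i\p_x^a(\kappa\p_v)^\beta$ with $i,|a|,|\beta|\leq K$.

\begin{lemma}[Interpolation]\label{interp}
If $N$ is large enough in terms of $d$, $K$ and $\delta$, then~\eqref{boot} implies, for $p\in\{4,\infty\}$,
\[
\nm{Zh}_{L^2}+\nm{Z\hw}_{L^2}\lesssim\mathcal B\jb t^\delta,\qquad
\nm F_{W^{K,p}}+\nm{Zh}_{L^p}+\nm{Z\hw}_{L^p}\lesssim\mathcal B\jb t^{-\alpha_*+\delta}.
\]
\end{lemma}

\begin{lemma}[Basic energy inequality]\label{basic}
There exists $c_1>0$ with the following property. Let $\mathcal L$ be built from any smooth field $(E,B)$ with $\nm{E(t)}_{L^\infty}\leq c_1(1+t)^{-2-\delta}$. Then
\begin{equation}\label{accr}
\tfrac12\tfrac d{dt}\nm{\hw'}_{L^2}^2\leq(\mathcal L\hw',\hw')_{L^2}.
\end{equation}
Suppose further that $\mathcal L\hw'=Wm\hv\cdot E'+\Sigma_1$, and set $J=j[W^{-1}\hw']+\Sigma_2$. Assume that $(E',B')$ solves Maxwell's evolution equations with current $J$, or that $E'=\QQ E'$, $B'=0$ and $\p_tE'=-\QQ J$. Then $\mathcal Y=\nm{(E',B',\hw')}_{L^2}$ satisfies
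\[
\tfrac d{dt}\mathcal Y\lesssim\kappa\mathcal Y+\nm{\Sigma_1}_{L^2}+\nm{\Sigma_2}_{L^2}.
\]
\end{lemma}
\begin{proof}
The vector field $(\hv,\mathcal F)$ is divergence-free, and $|\ell_t\cdot E|\leq|\lambda'|\jb v$ if $c_1$ is small. This gives~\eqref{accr}. Add the energy identity for the fields, in which the terms containing $c$ cancel. The coupling terms combine into
\[
\iint(W-W^{-1})\,m\hv\cdot E'\,\hw'\,dx\,dv,
\]
and $\nm{(W-W^{-1})m\hv}_{L^2_v}\lesssim\kappa$ by~\eqref{coeff}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{en}]
Since $\alpha_*\geq2+3\delta$, Lemma~\ref{interp} gives
\begin{equation}\label{low}
\nm F_{W^{1,\infty}}\lesssim\mathcal B\kappa^2,\qquad\nm{\nabla_v\hw}_{L^\infty}+\nm{\jb v\hw}_{L^\infty}\lesssim\mathcal B\kappa .
\end{equation}
In particular Lemma~\ref{basic} applies when $\mathcal B$ is small. It is shown below that each part of~\eqref{energy} has time derivative at most $C\kappa\mathcal E$. As $\kappa$ is integrable, Gr\"onwall's inequality then concludes the proof.

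\smallskip\noindent\emph{Spatial derivatives.}
For $|a|\leq N$, apply Lemma~\ref{basic} to $\p_x^a(E,B,\hw)$, with $\Sigma_1=[\mathcal L,\p_x^a]\hw$ and $\Sigma_2=0$. The Moser inequality
\[
\nm{[\p_x^a,F]\,\mathsf g}_{L^2}\lesssim\nm{\nabla_xF}_{L^\infty}\nm{\mathsf g}_{H^{N-1}}+\nm F_{H^N}\nm{\mathsf g}_{L^\infty}
\]
holds for $L^2_v$-valued $\mathsf g$, because the Gagliardo--Nirenberg inequalities behind it hold for Hilbert-valued functions. Take for $\mathsf g$ the components of $\nabla_v\hw$, $\ep\hv\otimes\nabla_v\hw$ and $\ell_t\hw$. By~\eqref{mixed} and~\eqref{low}, $\nm{\Sigma_1}_{L^2}\lesssim\kappa\mathcal E$.

\smallskip\noindent\emph{Velocity derivatives.}
For $|\beta|=N$, apply~\eqref{accr} to $\kappa^N\p_v^\beta\hw$. The derivative of $\kappa^N$ has a favourable sign, and the source in~\eqref{weq} contributes $O(\kappa^N\nm E_{L^2})$. By~\eqref{coeff},
\[
|[\mathcal L,\p_v^\beta]\hw|\lesssim\sum_{i=1}^N\Bigl(|\nabla_v^{N-i}\nabla_x\hw|+|B||\nabla_v^{N-i+1}\hw|+(|\lambda'|+|E|)|\nabla_v^{N-i}\hw|\Bigr).
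\]
After multiplication by $\kappa^N$, this is $O(\kappa\mathcal E)$ in $L^2$ by~\eqref{mixed} and~\eqref{low}.

\smallskip\noindent\emph{Velocity moments.}
Apply~\eqref{accr} to $\kappa\jb v^N\hw$. The derivative of $\kappa$ again has a favourable sign. The commutator is $\kappa(E\cdot\nabla_v\jb v^N)\hw$, and the source is $\kappa\jb v^NWm\hv\cdot E$. Both are $O(\kappa\mathcal E)$ in $L^2$.
\end{proof}

\section{Proof of the main theorem}\label{s6}
\subsection{Damping and scattering}
\begin{proof}[Proof of global existence and of parts~\ref{i}--\ref{iii}]
Local solutions are constructed in the standard way~\cite{Deg,Wol}, by iterating the linear system in which $\mathcal L$ is built from the previous iterate. On a short time interval, Sobolev's embedding can replace Lemma~\ref{interp}, so the proof of Proposition~\ref{en} bounds the iterates. Lemma~\ref{basic} gives contraction in $L^2$ and uniqueness. The solution continues as long as~\eqref{boot} holds with $\mathcal B$ small. It therefore suffices to improve~\eqref{boot}.

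\smallskip\noindent\emph{The nonlinear term.}
Let $Z'$ be an operator of the type $Z$ with $i,|a|,|\beta|\leq K-1$. Then $Z'n$ is a sum of products $\kappa^{-1}\p_x^{a'}F\cdot Zh$ with bounded coefficients. H\"older's inequality in the forms $L^4\times L^2\to L^{4/3}$ and $L^4\times L^4\to L^2$, together with Lemma~\ref{interp}, gives
\begin{equation}\label{n}
\nm{n(t)}_{W^{K_1,4/3}}\lesssim\mathcal B^2\jb t^{1-\alpha_*+3\delta},\qquad\nm{Z'n(t)}_{L^2}\lesssim\mathcal B^2\jb t^{1-2\alpha_*+3\delta}.
\end{equation}
Both bounds are integrable in time. Since $\rho[n]=0$, the source is admissible in Duhamel's formula
\begin{equation}\label{duh}
w(t)=U(t)w_\ini+\int_0^tU(t-\tau)(0,0,n(\tau))\,d\tau .
\end{equation}

\smallskip\noindent\emph{Decay in $L^4$.}
For $t\leq2$, Proposition~\ref{en} gives $\nm{w(t)}_{L^4}\lesssim\mathcal D$. Let $t\geq2$. Since $d/4>\alpha_*$, Proposition~\ref{dispersive} and~\eqref{t3} bound the first term of~\eqref{duh} by $C\mathcal Dt^{-\alpha_*}$.

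On $[t/2,t]$, Sobolev's embedding and unitarity bound the integral by
\[
\int_{t/2}^t\nm{n(\tau)}_{H^d}\,d\tau\lesssim\mathcal B^2t^{2-2\alpha_*+3\delta}\leq\mathcal B^2t^{-\alpha_*}.
\]
On $[0,t/2]$, subtract free transport. By Proposition~\ref{dispersive} and~\eqref{n}, the difference contributes $O(\mathcal B^2t^{-\alpha_*})$. For the transported part, use~\eqref{t3} and the scaled Sobolev inequality $\nm{\mathsf g}_{L^4_v}\lesssim\kappa^{-d/4}\nm{\jb{\kappa\nabla_v}^d\mathsf g}_{L^2_v}$. This bounds its contribution by
\[
\mathcal B^2t^{-\frac d4}\int_0^{t/2}\jb\tau^{\frac d4-\alpha_*}\jb\tau^{1-\alpha_*+(3+\frac d4)\delta}\,d\tau\lesssim\mathcal B^2t^{-\alpha_*},
\]
because $(4+d/4)\delta\leq\alpha_*-2$. Altogether,
\[
\mathcal E(t)\leq C\mathcal D,\qquad\nm{w(t)}_{L^4}\leq C(\mathcal D+\mathcal B^2)(1+t)^{-\alpha_*}.
\]
With $\mathcal B=4C\mathcal D$ and $\mathcal D_*$ small, this improves~\eqref{boot} by a factor $2$. The solution is therefore global and satisfies~\eqref{boot} for all times. Lemma~\ref{interp} now gives part~\ref{i}.

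\smallskip\noindent\emph{Scattering.}
Set $w_+=w_\ini+\int_0^\infty U(-\tau)(0,0,n(\tau))\,d\tau$. Unitarity and~\eqref{n} give part~\ref{ii}. Next, $\p_th^\sharp=\T(-t)(m\hv\cdot E+n)$, and $\T$ preserves the norm of $L^2_vW^{s,\infty}_x$. Hence
\[
\nm{\p_th^\sharp}_{L^2_vW^{s,\infty}_x}\lesssim\nm E_{W^{s,\infty}}+\nm n_{H^{s+d}}\lesssim\mathcal D\jb t^{-\alpha_*+\delta}.
\]
It follows that $h^\sharp(t)$ has a limit $h_\infty$, with
\begin{equation}\label{tail}
\nm{h^\sharp(t)-h_\infty}_{L^2_vW^{s,\infty}_x}\lesssim\mathcal D\jb t^{1-\alpha_*+\delta}.
\end{equation}
This proves part~\ref{iii}.
\end{proof}

\subsection{The electrostatic limit}
In this subsection $c<\infty$, and powers of $\mathcal D\leq1$ are absorbed into the constants. Write $E_L=\QQ E$ and $A=(-\Delta_x)^{-1}\nabla_x\cdot B$. Then
\[
B=\nabla_x\wedge A,\qquad\PP E=-\ep\p_tA,\qquad\ep^2\p_t^2A-\Delta_xA=\ep\PP j[h].
\]
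One has $L^{4/3}\cap L^2\subset L^{2d/(d+2)}\subset\dot H^{-1}$, and $U(t)$ commutes with $|\nabla_x|^{-1}$. Hence~\eqref{n} and~\eqref{duh} give, for all $t\geq0$,
\begin{equation}\label{neg}
\nm{|\nabla_x|^{-1}w(t)}_{L^2}+\nm{|\nabla_x|^{-1}n(t)}_{L^2}+\nm{A(t)}_{H^1}\lesssim1 .
\end{equation}
The comparison uses one lemma for each part of the field.

\begin{lemma}[Transverse fields]\label{trans}
For all $t\geq0$,
\[
\nm{\PP E(t)}_{W^{s,\infty}}+\nm{B(t)}_{W^{s,\infty}}\lesssim\jb{ct}^{-3}+\ep\jb t .
\]
\end{lemma}
\begin{proof}
Set $\mathsf u=\ep\p_tA+i|\nabla_x|A$ and $\mathsf u^\dagger=\mathsf u-i\ep|\nabla_x|^{-1}\PP j[h]$. The wave equation for $A$ gives
\[
\p_t\mathsf u^\dagger=ic|\nabla_x|\mathsf u^\dagger-i\ep|\nabla_x|^{-1}\PP\,\p_tj[h].
\]
By~\eqref{pert}, $\p_tj[h]=j[-\hv\cdot\nabla_xh+m\hv\cdot E+n]$. Thus~\eqref{n} and~\eqref{neg} show that $|\nabla_x|^{-1}j[h]$ and $|\nabla_x|^{-1}\p_tj[h]$ are bounded in $H^{s+d}$. Consequently
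\[
\nm{\mathsf u(t)-e^{ict|\nabla_x|}\mathsf u(0)}_{H^{s+d}}\lesssim\ep\jb t .
\]
The classical wave estimate $\nm{e^{i\tau|\nabla_x|}\psi}_{L^4}\lesssim\jb\tau^{-(d-1)/4}\nm\psi_{W^{d,4/3}}$ bounds the free wave in $W^{s+d,4}$ by $C\jb{ct}^{-3}$. The fields are recovered from $\mathsf u$ by Riesz transforms, and Sobolev's embedding concludes the proof.
\end{proof}

\begin{lemma}[Comparison in the energy norm]\label{comp}
For all $t\geq0$,
\[
\nm{E_L(t)-E^\VP(t)}_{L^2}+\nm{h(t)-h^\VP(t)}_{L^2}\lesssim\mathcal M+\ep\jb t^{1+\delta}.
\]
\end{lemma}
\begin{proof}
Pass to the canonical momentum, to first order in $\ep$, by setting
\[
f^\dagger=f-\ep A\cdot\nabla_vf=:\mu+mh^\dagger .
\]
With repeated indices summed, $\mathcal F+\ep(\p_t+\hv\cdot\nabla_x)A=E_L+\ep\hv_i\nabla_xA_i$. The Vlasov equation then gives
\begin{gather*}
(\p_t+\hv\cdot\nabla_x+E_L\cdot\nabla_v)f^\dagger=\ep\Sigma,\\
\Sigma=-\hv_i\nabla_xA_i\cdot\nabla_vf+A\cdot\nabla_v\bigl((\mathcal F-E_L)\cdot\nabla_vf\bigr)+A_i\,\p_{v_i}\hv\cdot\nabla_xf .
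\end{gather*}
Since $\alpha_*\geq2+3\delta$, Lemma~\ref{interp} shows that $\jb vWm^{-1}\p f$ is bounded in $L^\infty$ for $\p\in\{\nabla_x,\nabla_v,\nabla_v^2\}$, uniformly in time. The functions $\mathcal F-E_L$ and $\nabla_v\mathcal F$ are bounded as well. By~\eqref{neg},
\begin{equation}\label{dag}
\nm{Wm^{-1}\Sigma}_{L^2}\lesssim1,\qquad\nm{W(h^\dagger-h)}_{L^2}\lesssim\ep .
\end{equation}
Let $\mathcal L_L$ be the operator~\eqref{weq} built from the field $(E_L,0)$. It satisfies the hypothesis of Lemma~\ref{basic} for small $\mathcal D_*$, because $\QQ$ is bounded on $W^{d,4}\subset L^\infty$. Moreover,
\[
\mathcal L_L(Wh^\dagger)=Wm\hv\cdot E_L+\ep Wm^{-1}\Sigma .
\]

Let $m^\VP$ and $\ell^\VP$ denote $m$ and $\ell$ at $\ep=0$. The function $\hw^\VP=Wh^\VP$ satisfies
\begin{gather*}
\mathcal L_L\hw^\VP=Wm\hv\cdot E^\VP+(E_L-E^\VP)\cdot(\nabla_v\hw^\VP+\ell_t\hw^\VP)+\Sigma^\VP,\\
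\Sigma^\VP=(\hv-v)\cdot\nabla_x\hw^\VP+(\ell-\ell^\VP)\cdot E^\VP\,\hw^\VP-W(m\hv-m^\VP v)\cdot E^\VP .
\end{gather*}
Since $0\leq|v|^2/2-\en\leq\ep^2|v|^4$, the mean value theorem and~\eqref{hyp} give
\[
|\hv-v|+|\ell-\ell^\VP|+e^{2a_0\jb v}|m\hv-m^\VP v|\lesssim\ep^2\jb v^5 .
\]
By Lemma~\ref{interp}, $\nm{\Sigma^\VP}_{L^2}\lesssim\ep^2\jb t^\delta$.

Apply Lemma~\ref{basic} to $E'=E_L-E^\VP$ and $\hw'=Wh^\dagger-\hw^\VP$. The last display and~\eqref{dag} show that $\p_tE'=-\QQ(j[W^{-1}\hw']+\Sigma_2)$ with $\nm{\Sigma_2}_{L^2}\lesssim\ep$. By~\eqref{low} for the Vlasov--Poisson solution, the term $E'\cdot(\nabla_v\hw^\VP+\ell_t\hw^\VP)$ is $O(\kappa\mathcal Y)$ in $L^2$. Hence
\[
\tfrac d{dt}\mathcal Y\lesssim\kappa\mathcal Y+\ep\jb t^\delta,\qquad\mathcal Y(0)\lesssim\mathcal M+\ep .
\]
Gr\"onwall's inequality and~\eqref{dag} give the claim.
\end{proof}

\begin{proof}[Proof of~\eqref{limit1} and~\eqref{limit2}]
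Set $\xi=\mathcal M+\ep$. For $\xi\geq1$ both estimates follow from parts~\ref{i} and~\ref{iii}, so assume $\xi<1$ and set $t_*=\xi^{-1/\alpha_*}$. The two profiles use different shifts, and
\[
\nm{h^\sharp(t)-h^{\VP,\sharp}(t)}_{L^2}\leq\nm{h(t)-h^\VP(t)}_{L^2}+t\,\nm{(\hv-v)\cdot\nabla_xh^\VP(t)}_{L^2}\lesssim\xi\jb t^{1+\delta}.
\]
Both profiles and both fields are bounded in $H^N$. Taking $N\geq(s+d)/\delta$, interpolation and Sobolev's embedding give, for $t\leq t_*$,
\[
\nm{h^\sharp(t)-h^{\VP,\sharp}(t)}_{L^2_vW^{s,\infty}_x}+\nm{E_L(t)-E^\VP(t)}_{W^{s,\infty}}\lesssim(\xi t_*^{1+\delta})^{1-\delta}\leq\xi^{1-\frac1{\alpha_*}-2\delta}.
\]
On the same interval, Lemma~\ref{trans} bounds the transverse fields by $C(\jb{ct}^{-3}+\xi^{1-1/\alpha_*})$.

For $t\geq t_*$, \eqref{tail} shows that each profile, and each scattering state, lies within
\[
Ct_*^{1-\alpha_*+\delta}\leq C\xi^{1-\frac1{\alpha_*}-\delta}
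\]
of the corresponding profile at time $t_*$. By Lemma~\ref{interp}, the fields of both solutions are bounded by the same quantity. The choice of $\delta$ gives $2\delta\leq1/\alpha-1/\alpha_*$, and both estimates follow.
\end{proof}

\appendix
\section{Lower bounds for the dispersion functions}\label{appA}
\begin{proof}[Proof of Lemma~\ref{lower}]
For real $z$ with $0<|z|<c$, one has $\Im S_\bullet=-\pi zq_\bullet(z)\neq0$. For real $z$ with $|z|\geq c$, evenness gives
\begin{equation}\label{pos}
S_\bullet(z)=\int\frac{z^2q_\bullet(u)}{z^2-u^2}\,du>0,\qquad-zS_\bullet'(z)=\int\frac{2z^2u^2q_\bullet(u)}{(z^2-u^2)^2}\,du>0 .
\end{equation}
For $\Im z>0$, the arguments of $z$ and $C_{q_\bullet}(z)$ lie in $(0,\pi)$ and $(-\pi,0)$ respectively. Hence $S_\bullet(z)\notin(-\infty,0]$ whenever $z\neq0$ and $\Im z\geq0$.

\smallskip\noindent\emph{Part~\ref{lo}.}
Near the origin, $S_T=-i\pi q_T(0)z+O(|z|^2)$, and $\Re(-iz)\geq0$. So for $|z|\leq z_0$, with $z_0$ small,
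\[
|c^2r^2+S_T|\gtrsim c^2r^2+|z|,\qquad|\omega|^2\leq z_0^2c^2r^2,\qquad\Re(r^2+k_D^2-zC_q)\geq k_D^2/2 .
\]
This gives both bounds in that range.

For $|z|\geq z_0$, use continuity in $(\ep,z)$ and the limit $S_\bullet(\infty)=\int q_\bullet>0$. They show that $S_\bullet$ stays in a compact subset of $\mathbb C\setminus(-\infty,0]$ that does not depend on $\ep$. Thus $|\nu^2r^2+S_\bullet|\gtrsim1+\nu^2r^2$. If $\omega_0$ is small, the same bound holds for $|D_\bullet|$. Together with~\eqref{DL}, this proves~\ref{lo}.

\smallskip\noindent\emph{Part~\ref{hi}.}
Take $\eta_0\leq\omega_0/4$. Since $S_\bullet$ is bounded and $|\omega|\geq\omega_0$, the inequality $|D|\leq\eta_0\Delta$ gives $|\omega|^2\sim1+\nu^2r^2$. Now
\[
-r\p_rD=2\nu^2r^2-zS_\bullet'(z).
\]
If $\nu r$ is large, the first term dominates. If $|z|$ is large, then~\eqref{expansion} and $\Im\omega\leq|\Re\omega|/4$ give $\Re(-zS_\bullet')\gtrsim|z|^{-2}$. The claim holds in both cases, with thresholds independent of $\eta_0$.

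In the remaining case $\nu r\lesssim1$ and $|z|\lesssim1$, so $|\omega|\sim1$ and $r\gtrsim1$. Also $r\lesssim1$. For $D_T$ this is because $\nu\geq1$. For $D_L$ it is because $|\omega|^2/2\leq|S_L|\lesssim|z|^2$. The parameters $(\ep,\nu,\omega,r)$ therefore range over a compact set.

If the claim failed for every $\eta_0$, there would be a point of this set with $\omega$ real and $D=\p_rD=0$. There $\Im D=0$ forces $|z|\geq c$. But then $-r\p_rD>0$ by~\eqref{pos}, a contradiction.
\end{proof}

\section{Interpolation}\label{appB}
\begin{proof}[Proof of Lemma~\ref{interp}]
Let $R=(1+t)^{\delta/(3K+d)}$. With $\chi\in C_c^\infty(\R^d)$ equal to $1$ on the unit ball, set
\[
\mathcal C=\chi(i\nabla_x/R)\,\chi(i\kappa\nabla_v/R)\,\chi(v/R).
\]
By Young's inequality, $Z\mathcal C$ maps $L^q$ to $L^p$, for $q\leq p$, with norm $O(R^{3K+d})$. Since $\lambda R\lesssim1$, the weight $W$ is bounded on the support of $\chi(v/R)$. Hence, for $p\in\{4,\infty\}$,
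\[
\nm{Z\mathcal C\hw}_{L^2}\lesssim\jb t^\delta\nm h_{L^2},\qquad\nm{Z\mathcal C\hw}_{L^p}\lesssim\jb t^\delta\nm h_{L^4}.
\]

Let $\mathsf g=(1-\mathcal C)\hw$, and define
\[
\nm{\mathsf g}_*=\nm{\mathsf g}_{H^N}+\kappa^N\nm{\nabla_v^N\mathsf g}_{L^2}+\nm{\jb v^N\mathsf g}_{L^2}.
\]
The three cutoffs are uniformly bounded for this norm, and $\nm\hw_*\leq\kappa^{-1}\mathcal B$. Therefore
\[
\nm{\mathsf g}_*\lesssim\kappa^{-1}\mathcal B,\qquad\nm{\mathsf g}_{L^2}\lesssim R^{-N}\kappa^{-1}\mathcal B .
\]
Integration by parts and the Cauchy--Schwarz inequality give
\[
\nm{Z\mathsf g}_{H^d}^2\lesssim\nm{\jb v^{2K}\mathsf g}_{L^2}\sum_{|a|+|\beta|\leq4K+2d}\nm{\p_x^a(\kappa\p_v)^\beta\mathsf g}_{L^2}.
\]
For $N\geq8K+4d$, each factor on the right is at most $C\nm{\mathsf g}_{L^2}^{1/2}\nm{\mathsf g}_*^{1/2}$. Thus
\[
\nm{Z\mathsf g}_{H^d}\lesssim R^{-N/2}\kappa^{-1}\mathcal B\lesssim\mathcal B\jb t^{-\alpha_*}
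\]
when $N$ is large. Sobolev's embedding and~\eqref{boot} give the bounds for $Z\hw$. Those for $Zh$ follow because $W^{-1}$ has bounded derivatives. The bound for $F$ is obtained in the same way, using only the cutoff in $x$.
\end{proof}

\end{document}
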